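\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\etaa{{\boldsymbol\eta}}
\def\zetaa{{\boldsymbol\zeta}}
\def\phii{{\boldsymbol\varphi}}
\def\vv{{\boldsymbol v}}
\def\kk{{\boldsymbol k}}
\renewcommand{\Pr}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\En}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\mes}{{\rm mes}\,}

\begin{document}

\title{Balance of the Two Tails of Gaussian Chaos\\ via Random Trigonometric Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a multiple Wiener--It\^o integral $F\neq0$ of order $q$ we prove that the
integrated upper and lower tails of $F$ are comparable at every level, up to a
factor $Cq$ with $C$ an absolute constant. In particular, $\Pr\{F>0\}\ge c/q$,
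whereas the bounds given by hypercontractivity are exponentially small in $q$.
We also show that the zero set of an eigenfunction of the Ornstein--Uhlenbeck
operator, of any order and in any dimension, has at least half the Gaussian
area of a hyperplane through the origin. The method covers homogeneous
multilinear forms in symmetric unimodal random variables. For spheres and for
the standard tori it gives the Donnelly--Fefferman quasi-symmetry theorem with
a constant that is linear in the dimension.
\end{abstract}

\section{Introduction and Main Results}

Let $\etaa=(\eta_1,\ldots,\eta_d)$ have independent standard normal
coordinates, and let $g:\R^d\to\R$ be a polynomial such that
\begin{equation}\label{OU}
\Delta g(\vv)-(\vv,\nabla g(\vv))=-q\,g(\vv),\qquad \vv\in\R^d,
\end{equation}
for an integer $q\ge1$. Equivalently, $g$ is a linear combination of products
of Hermite polynomials of total degree $q$. Every homogeneous harmonic
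polynomial of degree $q$ satisfies \eqref{OU}, and so does, in particular,
every multilinear form $\sum_{|I|=q}a_I\prod_{i\in I}v_i$.

We call $F=g(\etaa)$, and any $L^2$-limit of such random variables as
$d\to\infty$, a {\it Wiener chaos of order} $q$. These are exactly the multiple
Wiener--It\^o integrals of order $q$, see Janson (1997). A Wiener chaos has mean
zero. It is symmetric if $q$ is odd, but for even $q$ it may be skewed. The
question of this paper is how far its two tails can be out of balance,
uniformly in the number of variables and in the coefficients.

The far tails of Gaussian chaos are well understood. Borell (1978) found their
logarithmic asymptotics, and Lata{\l}a (2006) obtained two-sided bounds with
constants depending on $q$. For a fixed homogeneous function $g$ with
non-degenerate maxima on the unit sphere, Hashorva, Korshunov and Piterbarg
(2015) derived asymptotic expansions of $\Pr\{g(\etaa)>x\}$ as $x\to\infty$.
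Much less is known at levels comparable with the typical size of $F$, even at
$x=0$. The standard bound comes from the Cauchy--Schwarz inequality and
hypercontractivity:
\begin{equation}\label{classical}
\Pr\{F>0\}\ge\frac{(\E|F|)^2}{4\,\E F^2}\ge\frac14e^{-2q},
\end{equation}
see O'Donnell (2014, Chapters 9 and 11). For bounds of this kind and their use
in optimisation see Alon et al.\ (2004) and, for $q=2$, He et al.\ (2008). To
our knowledge, all dimension-free bounds available so far decay exponentially
in $q$. The loss is built into the method: for $F=\eta_1\cdots\eta_q$ the
middle term of \eqref{classical} equals $(2/\pi)^q/4$. Moreover, the argument
applies to all centered polynomials of degree $q$, and in that class
exponential decay really occurs, see Example~2 below.

We show that for a Wiener chaos the exponential factor can be replaced by a
linear one, at all levels simultaneously. No moment comparison of order $q$ is
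used. We restrict $g$ to the random ellipse
$\etaa\cos\theta+\etaa'\sin\theta$, where $\etaa'$ is an independent copy of
$\etaa$, and study the real and complex zeros of the resulting trigonometric
polynomial. This rotation goes back to Maurey and Pisier. Kane (2011) combined
it with the trivial upper bound on the number of real zeros in order to
estimate the Gaussian area of an algebraic hypersurface from above. We need
information in the opposite direction, namely that real zeros exist and are
well separated, and both facts will be extracted from \eqref{OU}.

Throughout, $c$ and $C$ are positive absolute constants whose values may change
from line to line, and $y^\pm:=\max(\pm y,0)$.

\subsection{The two tails}

\begin{theorem}\label{th:tails}
Let $F$ be a Wiener chaos of order $q\ge1$. Then, for all $x>0$,
\begin{equation}\label{main}
\int_0^x\Pr\{F<-y\}\,{\rm d}y\le C\int_0^x\Pr\{F>y\}\,{\rm d}y+Cq\,x\,\Pr\{F>x\}.
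\end{equation}
Moreover, if $p:=\Pr\{|F|\ge x\}$, then
\begin{equation}\label{quantile}
\Pr\{F>cpx\}\ge cp/q.
\end{equation}
In particular, if $F$ is not identically zero, then
\begin{equation}\label{sign}
\Pr\{F>0\}\ge c/q.
\end{equation}
\end{theorem}

The theorem applies to $-F$ as well. Since
$x\Pr\{F>x\}\le\int_0^x\Pr\{F>y\}{\rm d}y$, it gives the two-sided relation
\begin{equation}\label{twosided}
\frac cq\le\frac{\E\min(F^+,x)}{\E\min(F^-,x)}\le Cq\quad\mbox{for all }x>0.
\end{equation}
The ratio tends to $1$ as $x\to\infty$ and to $\Pr\{F>0\}/\Pr\{F<0\}$ as
$x\downarrow0$. By \eqref{quantile}, each of $F$ and $-F$ exceeds an absolute
multiple of the median of $|F|$ with probability at least $c/q$.

\subsection{The zero set}

Denote the Gaussian area of the zero set of $g$ by
$$
A(g):=(2\pi)^{-d/2}\int_{\{g=0\}}e^{-\|\vv\|^2/2}\,{\rm d}V,
$$
where ${\rm d}V$ is the $(d-1)$-dimensional Hausdorff measure. A hyperplane
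through the origin has area $1/\sqrt{2\pi}$. Kane (2011) proved the sharp upper
bound $q/\sqrt{2\pi}$ for polynomials of degree $q$. From below, the Gaussian
isoperimetric inequality and \eqref{classical} give only an exponentially small
bound. In fact there is a lower bound that does not depend on $q$ at all.

\begin{theorem}\label{th:zero}
Let $g\not\equiv0$ be a polynomial satisfying \eqref{OU}. Then
\begin{equation}\label{area}
\frac1{2\sqrt{2\pi}}\le A(g)\le Cq\min\bigl(\Pr\{g(\etaa)>0\},\Pr\{g(\etaa)<0\}\bigr).
\end{equation}
\end{theorem}

The second inequality is a reverse isoperimetric inequality. The factor $q$ in
it has the right order, as the polynomial $g(\vv)=v_1\cdots v_q$ shows. Both
inequalities fail for general polynomials, already of degree two.

\subsection{Spherical and unimodal chaos}

The proof uses the Gaussian distribution only through the existence of a
suitable random closed curve. Such curves are available in other settings. Let
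$\Sp_{d-1}$ be the unit sphere in $\R^d$ and let $\T:=\R/2\pi\Z$.

\begin{theorem}\label{th:other}
Let $F$ and $M$ be as in one of the following cases.
\begin{description}
\item[(i)] $F=g(\zetaa)$, where $\zetaa$ is uniform on $\Sp_{d-1}$, $d\ge2$,
and $g$ is a spherical harmonic of degree $q\ge1$; here $M=\min(q,d-1)$.
\item[(ii)] $F=g(\phii)$, where $\phii$ is uniform on $\T^d$ and $g$ is a real
solution of $\Delta g=-\mu g$, $\mu>0$; here $M=\min(\mu,d)$.
\item[(iii)] $F=\sum_{|I|=q}a_I\prod_{i\in I}X_i$, where $X_1,\ldots,X_d$ are
independent, symmetric and unimodal; here $M=q$.
\end{description}
Then \eqref{main} and \eqref{quantile} hold with $M$ in place of $q$. In
particular, $\Pr\{F>0\}\ge c\,\Pr\{F\ne0\}/M$.
\end{theorem}

No moment assumption is made in (iii). Cases (i) and (ii) belong to nodal
geometry. The quasi-symmetry theorem of Donnelly and Fefferman (1988) says
that, on a closed connected real-analytic Riemannian manifold, a non-constant
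Laplace eigenfunction is positive on a proportion of the volume which is
bounded below independently of the eigenvalue. For local versions see Nazarov
et al.\ (2005) and Wang (2026), and for the torus see Mart\'inez and Torres de
Lizaur (2022). The constants in these results depend on the manifold or on the
dimension. Theorem~\ref{th:other} shows that on $\Sp_{d-1}$ and on $\T^d$ the
proportion is at least $c/d$.

Section~\ref{sec:disc} contains comments and examples. The three theorems are
proved in Sections~\ref{sec:1}, \ref{sec:2} and \ref{sec:3}.

\section{Discussion and Examples}\label{sec:disc}

Every concave non-decreasing function $\psi$ on $[0,\infty)$ with $\psi(0)=0$ is
an increasing limit of positive combinations of the functions $\min(y,x)$.
Hence \eqref{twosided} gives $\E\psi(F^-)\le Cq\,\E\psi(F^+)$. For powers,
integration of \eqref{main} against $x^{s-2}{\rm d}x$ gives the more precise
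bound
$$
\E(F^-)^s\le C\bigl(1+q(1-s)\bigr)\,\E(F^+)^s,\qquad 0<s<1.
$$
Theorem~\ref{th:tails} also applies to all linear combinations of Wiener
chaoses $F_1,\ldots,F_k$ of order $q$. If these are linearly independent, then
the vector $(F_1,\ldots,F_k)$ falls into each open half-space through the
origin with probability at least $c/q$, whatever $k$ is.

\medskip
\textbf{Example 1.} (The tails have to be integrated)
Let $g(\vv)=\sum_{i<j}v_iv_j$, $d\ge3$. On the unit sphere the maximum of $g$
is $(d-1)/2$ and its minimum is $-1/2$. Therefore
$\log\Pr\{g(\etaa)>x\}\sim-x/(d-1)$, while $\log\Pr\{g(\etaa)<-x\}\sim-x$ as
$x\to\infty$. The normalised limit as $d\to\infty$ is $\eta_1^2-1$, which is
bounded below. So the two tails cannot be compared pointwise, even after a
change of the level by a constant factor.

\medskip
\textbf{Example 2.} (Neighbouring orders cannot be mixed)
Let $m\ge1$, $k\ge2$, $q:=2m+2k$, $b:=k-1/2$ and
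$$
F:=-\eta_1^{2k}L_m^{(b)}(\eta_1^2/2),
$$
where $L_m^{(b)}$ is the Laguerre polynomial. Then $F$ is orthogonal to all
polynomials in $\eta_1$ of degree less than $2m$, so it is a sum of Wiener
chaoses whose orders lie between $q-2k$ and $q$. The function
$f(y)=y^{(b+1)/2}e^{-y/2}L_m^{(b)}(y)$ satisfies
$$
f''(y)=\Bigl(\frac{b^2-1}{4y^2}-\frac{2m+b+1}{2y}+\frac14\Bigr)f(y).
$$
The coefficient is positive for $0<y\le k^2/(8q)$. Since $f(0)=0$ and $f$ is
positive to the right of $0$, it remains positive on this interval by
convexity. Hence
$$
\Pr\{F>0\}\le\Pr\{\eta_1^2/2>k^2/(8q)\}\le e^{-k^2/(8q)}.
$$
Thus no polynomial lower bound holds once the orders are spread over a window
much longer than $\sqrt{q\log q}$.

\medskip
\textbf{Example 3.} (Random signs)
Let $\varepsilon_v$ be independent random signs indexed by the non-zero vectors
$v$ of $\{0,1\}^k$, with arithmetic modulo $2$, and let
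$$
F:=\sum_{u\ne0}\ \prod_{v:\,(u,v)=1}\varepsilon_v.
$$
This is the Fourier expansion associated with the Hamming code. It is a
homogeneous multilinear form of degree $q=2^{k-1}$. It equals $2^k-1$ if the
vectors $v$ with $\varepsilon_v=-1$ sum to zero, and it equals $-1$ otherwise.
So $\Pr\{F>0\}=1/(2q)$, and no bound of better order than $1/q$ can hold for
all symmetric distributions. Random signs are not unimodal, and
Theorem~\ref{th:other} does not cover them. The example therefore does not show
that \eqref{sign} is optimal. The exact order of $\inf\Pr\{F>0\}$ for Wiener
chaos is not determined in this paper.

\section{Proof of Theorem \ref{th:tails}}\label{sec:1}

All three theorems rest on the following result. A random trigonometric
polynomial $T$ is called stationary if $T(\cdot+\theta)$ has the same
distribution as $T$ for every $\theta$.

\begin{lemma}\label{l:main}
Let $T$ be a stationary real trigonometric polynomial of degree at most $q$.
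Suppose that $T(0)$ is measurable with respect to a $\sigma$-algebra $\F$ and
that
\begin{equation}\label{H1}
T''(0)=-\mu T(0)+\xi,
\end{equation}
where $\mu\in(0,q^2]$ is a constant, $\E\xi^4<\infty$ and
\begin{equation}\label{H2}
\E\{\xi\mid\F\}=0,\qquad \E\{\xi^4\mid\F\}\le81\bigl(\E\{\xi^2\mid\F\}\bigr)^2.
\end{equation}
Then, for all $x>0$,
\begin{equation}\label{abs1}
\E\min(T(0)^-,x)\le C\,\E\min(T(0)^+,x)+C\frac{q^2}{\mu}\,x\,\Pr\{T(0)>x\}.
\end{equation}
If in addition all zeros of $T$ in $\T$ are simple with probability one, then
their number $N$ satisfies
\begin{equation}\label{abs2}
\mu/q\le\E N\le Cq\,\Pr\{T(0)>0\}.
\end{equation}
\end{lemma}

The idea is as follows. If $T$ has no real zeros, then the average of $T''/T$
over the circle is non-negative, whereas \eqref{H1} says that $T''(0)/T(0)$ has
conditional mean $-\mu$. Lemma~\ref{l:energy} shows that each real zero can
account for at most $q$ of this difference, so $\E N\ge\mu/q$. If the arcs on
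which $T>0$ were much shorter than $1/q$, then $T''/T$ would take large
positive values much more often than large negative ones. This is excluded by
\eqref{H2}. Lemma~\ref{l:real} makes the second step precise for polynomials
with only real zeros, and Lemma~\ref{l:complex} controls the effect of the
remaining zeros.

These three lemmas are deterministic. We write $\mes$ for the uniform
probability measure on $\T$ and $\langle f\rangle$ for the mean of $f$ with
respect to it. Functions of a complex variable $z$ are averaged at
$z=e^{i\theta}$. Let $S\not\equiv0$ be a real trigonometric polynomial of
degree $n\le q$ whose real zeros $\theta_1,\ldots,\theta_N\in\T$ are simple.
The remaining roots of the algebraic polynomial $z^nS$ come in pairs $z_j$,
$1/\bar z_j$, where $0<|z_j|<1$, $j=1,\ldots,m$, and $N/2+m=n$. Thus $S=RQ$,
where
$$
R(\theta):=\prod_{j=1}^N\sin\frac{\theta-\theta_j}2,\qquad
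Q(\theta):={\rm const}\cdot\prod_{j=1}^m|1-\bar z_je^{i\theta}|^2.
$$
Define the energy of the non-real zeros by
\begin{equation}\label{energy}
\En:=2\sum_{k=1}^\infty\Bigl|\sum_{j=1}^mz_j^k\Bigr|^2
=2\sum_{j,l=1}^m\frac{z_j\bar z_l}{1-z_j\bar z_l}.
\end{equation}

\begin{lemma}\label{l:energy}
For $\varepsilon>0$ let
$I_\varepsilon:=\langle SS''/(S^2+\varepsilon^2)\rangle$. Then
$$
I_\varepsilon\ge-q^2\qquad\mbox{and}\qquad
\liminf_{\varepsilon\downarrow0}I_\varepsilon\ge\En-qN.
$$
\end{lemma}

\begin{proof}
The case $n=0$ is trivial, so let $n\ge1$. The curve $S+i\varepsilon$ lies in
the upper half-plane and has winding number zero about the origin. Hence
exactly $n$ of the $2n$ roots of $z^n(S+i\varepsilon)$ lie in the unit disc,
and
$$
S+i\varepsilon={\rm const}\cdot\prod_{j=1}^n(1-a_je^{-i\theta})(1-\bar b_je^{i\theta}),
\qquad |a_j|,|b_j|<1.
$$
The logarithmic derivative of this product is
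$i\sum_{j}\sum_{k\ge1}(a_j^ke^{-ik\theta}-\bar b_j^{\,k}e^{ik\theta})$.
Integration by parts gives
$$
I_\varepsilon={\rm Re}\,\Bigl\langle\frac{S''}{S+i\varepsilon}\Bigr\rangle
={\rm Re}\,\Bigl\langle\Bigl(\frac{S'}{S+i\varepsilon}\Bigr)^2\Bigr\rangle
=\sum_{j,l=1}^n2\,{\rm Re}\,\frac{a_j\bar b_l}{1-a_j\bar b_l}.
$$
Every term exceeds $-1$, because ${\rm Re}\,\frac z{1-z}>-\frac12$ for $|z|<1$.
This proves the first bound. By continuity of the roots, we can number them so
that $a_j\to z_j$ and $b_j\to z_j$ as $\varepsilon\downarrow0$, for $j\le m$.
The sum of the terms with $j,l\le m$ then tends to $\En$. The number of the
other terms is $n^2-m^2=(n+m)N/2\le qN$.
\end{proof}

Next we consider the factor $R$. Set
$$
u:=\frac{R'}R=\frac12\sum_{j=1}^N\cot\frac{\theta-\theta_j}2,
\qquad\mbox{so that}\qquad \frac{R''}R=u^2+u'.
$$
Part (i) of the next lemma is the periodic form of a classical identity of
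Boole (1857).

\begin{lemma}\label{l:real}
Let $N>0$. Then
\begin{description}
\item[(i)] $u$ has the Cauchy distribution with scale $N/2$ under $\mes$;
\item[(ii)] $\bigl\langle\sqrt{(R''/R)^-}\bigr\rangle\le N$;
\item[(iii)] for every $s\ge q$,
$$
\mes\{R''/R>s^2\}\ge\frac N{8\pi s}-\mes\{S>0\}.
$$
\end{description}
\end{lemma}

\begin{proof}
(i) The function $h(z)=\frac12\sum_j(e^{i\theta_j}+z)/(e^{i\theta_j}-z)$ has
positive real part in the unit disc, $h(0)=N/2$, and its boundary values are
$iu$. The mean value property of the bounded analytic function $e^{-th}$ gives
$\langle e^{-itu}\rangle=e^{-tN/2}$ for $t>0$.

(ii) We have $u'=-\sum_j\rho_j^{-2}$, where
$\rho_j:=2|\sin((\theta-\theta_j)/2)|$ and $|\rho_j'|\le1$. Put
$\ell:=|u'|^{-1/2}$ and $v:=u\ell$. Between consecutive zeros of $R$,
$$
|\ell'|\le\frac{\sum_j\rho_j^{-3}}{(\sum_j\rho_j^{-2})^{3/2}}\le1,\qquad
\frac{R''}R=\frac{v^2-1}{\ell^2},\qquad
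v'=\frac{v\ell'-1}\ell\le-\frac{1-|v|}\ell.
$$
Thus $v'<0$ wherever $|v|<1$, so on each such arc $v$ takes every value in
$(-1,1)$ at most once. Changing the variable to $v$, we bound the integral of
$\sqrt{(R''/R)^-}$ over the arc by
$$
\int_{-1}^1\frac{\sqrt{1-v^2}}{1-|v|}\,{\rm d}v=\pi+2<2\pi.
$$
There are $N$ arcs, and (ii) follows.

(iii) Let $\lambda:=2s$, so that $\lambda\ge N$. By (i) and the inequality
$\arctan y\ge11y/12$ for $0\le y\le1/2$,
$$
\mes\{|u|>\lambda\}=\frac2\pi\arctan\frac N{2\lambda}\ge\frac{11}{12}\cdot\frac N{\pi\lambda}.
$$
Since the zeros are simple, $S$ is negative on exactly $N/2$ of the arcs. On
each arc $u$ decreases from $+\infty$ to $-\infty$, so the integral of
$|u'|/u^2$ over the part where $|u|>\lambda$ equals $2/\lambda$. Hence
$$
\mes\Bigl\{S<0,\ |u|>\lambda,\ |u'|\ge\frac34u^2\Bigr\}
\le\frac1{2\pi}\cdot\frac N2\cdot\frac43\cdot\frac2\lambda=\frac23\cdot\frac N{\pi\lambda}.
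$$
At all other points where $S<0$ and $|u|>\lambda$ we have
$R''/R=u^2-|u'|>u^2/4>s^2$. The measure of the set of these points is at least
$N/(4\pi\lambda)-\mes\{S>0\}$.
\end{proof}

We measure the size of second derivatives by the increasing function
$$
\Theta(t):=\min(\sqrt t,\ t^2/q^3),\qquad t\ge0.
$$
It equals $\sqrt t$ for $t\ge q^2$, and it satisfies
\begin{equation}\label{Theta}
\Theta(t)\le t/q,\qquad\Theta(\lambda t)\le\max(1,\lambda^2)\Theta(t),\qquad
\Theta(s+t)\le4\Theta(s)+4\Theta(t).
\end{equation}

\begin{lemma}\label{l:complex}
We have
$$
\Bigl\langle\Theta\Bigl(\Bigl|\frac{S''}S-\frac{R''}R\Bigr|\Bigr)\Bigr\rangle
\le C\Bigl(N+\frac\En q\Bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $m\ge1$. Introduce
$$
\Psi(z):=\sum_{j=1}^m\frac{\bar z_jz}{1-\bar z_jz},\qquad
B(z):=\prod_{j=1}^m\frac{z-z_j}{1-\bar z_jz},\qquad
\Pi(z):=\sum_{j=1}^m\frac{1-|z_j|^2}{|1-\bar z_jz|^2}.
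$$
On the unit circle,
\begin{equation}\label{Psi}
w:=\frac{Q'}Q=2\,{\rm Im}\,\Psi,\qquad \Pi=m+2\,{\rm Re}\,\Psi\le q+2|\Psi|,\qquad
\langle|\Psi|^2\rangle=\En/2.
\end{equation}
We estimate $\Psi'$ by an integral representation which is standard in proofs
of Bernstein inequalities for rational functions, see e.g., Baranov (2005). The
functions $\Psi/B$ and $\Psi/B^2$ are analytic and bounded outside the unit
disc. Hence, by Cauchy's formula, for $|z|<1$,
$$
\Psi'(z)=\frac1{2\pi i}\oint_{|\tau|=1}\Psi(\tau)
\frac{(1-B(z)/B(\tau))^2}{(\tau-z)^2}\,{\rm d}\tau.
$$
By continuity this remains true for $|z|=1$. Since $|B|=1$ on the circle,
$$
|\Psi'(z)|\le\bigl\langle K(\cdot,z)|\Psi|\bigr\rangle,\qquad
K(\tau,z):=\Bigl|\frac{B(\tau)-B(z)}{\tau-z}\Bigr|^2.
$$
The kernel $K$ is symmetric. Poisson's formula gives
$\langle K(\cdot,z)\rangle=(1-|B(z)|^2)/(1-|z|^2)$ for $|z|<1$, and therefore
$\langle K(\cdot,z)\rangle=\Pi(z)$ for $|z|=1$. Jensen's inequality for the
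convex increasing function $\phi(t)=t^2/(q+t)$ now yields
$$
W(z):=\frac{|\Psi'(z)|^2}{q\Pi(z)+|\Psi'(z)|}
=\Pi(z)\,\phi\Bigl(\frac{|\Psi'(z)|}{\Pi(z)}\Bigr)
\le\bigl\langle K(\cdot,z)\phi(|\Psi|)\bigr\rangle.
$$
Averaging over $z$ and using \eqref{Psi}, we get
$\langle W\rangle\le\langle\Pi\,\phi(|\Psi|)\rangle\le2\langle|\Psi|^2\rangle=\En$.

Put $U:=|\Psi|+\sqrt W$, so that $\langle U^2\rangle\le3\En$. By the definition
of $W$ and by \eqref{Psi},
$$
|\Psi'|\le W+\sqrt{q\Pi W}\le W+(q+|\Psi|)\sqrt W\le U^2+qU.
$$
Since $|w|\le2U$ and $|w'|\le2|\Psi'|$,
$$
\Bigl|\frac{S''}S-\frac{R''}R\Bigr|=|2uw+w^2+w'|\le4|u|U+6U^2+2qU.
$$
Both $\Theta(U^2)$ and $\Theta(qU)$ are at most $U^2/q$. The same bound holds
for $\Theta(|u|U)$ if $|u|\le q$. If $|u|>q$, then we use
$$
\Theta(|u|U)\le\sqrt{|u|U}=\bigl(q^{1/3}|u|^{2/3}\bigr)^{3/4}\bigl(U^2/q\bigr)^{1/4}
\le q^{1/3}|u|^{2/3}+U^2/q.
$$
If $N=0$, then $u=0$. Otherwise, by Lemma~\ref{l:real}(i), the density of $|u|$
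at $s$ is at most $N/(\pi s^2)$, so that
$\langle q^{1/3}|u|^{2/3}{\mathbb I}\{|u|>q\}\rangle\le3N/\pi$. It remains to
add these bounds by means of \eqref{Theta}.
\end{proof}

Lemmas~\ref{l:real}(ii) and \ref{l:complex} give
\begin{equation}\label{negpart}
\bigl\langle\Theta\bigl((S''/S)^-\bigr)\bigr\rangle\le C(N+\En/q).
\end{equation}
On the other hand, by Lemma~\ref{l:real}(iii), for every $L>1$,
$$
\bigl\langle\Theta(|R''/R|)\bigr\rangle\ge\int_q^{Lq}\mes\{R''/R>s^2\}\,{\rm d}s
\ge\frac N{8\pi}\log L-Lq\,\mes\{S>0\}.
$$
Together with Lemma~\ref{l:complex} this gives
\begin{equation}\label{pospart}
N\log L\le C\Bigl(Lq\,\mes\{S>0\}+\bigl\langle\Theta(|S''/S|)\bigr\rangle+N+\En/q\Bigr),
\end{equation}
where $C$ does not depend on $L$. Both \eqref{negpart} and \eqref{pospart} also
hold for $N=0$, when $R=1$.

\begin{proof}[Proof of Lemma \ref{l:main}]
For \eqref{abs1} we may assume by scaling that $x=1$. In this case let $a$ be a
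random level, independent of $T$ and $\F$, with the triangular density
$\omega(y)=(2-|4y-10|)^+$ on $[2,3]$. For \eqref{abs2} let $a:=0$. We add $a$
to $\F$, which does not affect \eqref{H2}.

In both cases $S:=T-a$ is stationary, and almost surely its zeros are simple
and $S(0)\ne0$. In the first case this is because $T$ has finitely many
critical values. From now on $N$, $\En$ and $I_\varepsilon$ refer to this
random polynomial $S$. By stationarity, the expectation of an average over
$\T$ equals the expectation at $\theta=0$.

{\it Step 1: a lower bound for $\E N$.} By \eqref{H1} and \eqref{H2},
$$
\E I_\varepsilon=-\mu\,\E\frac{T(0)(T(0)-a)}{(T(0)-a)^2+\varepsilon^2}.
$$
Since $I_\varepsilon\ge-q^2$, Fatou's lemma and Lemma~\ref{l:energy} give
\begin{equation}\label{Fatou}
\E\En-q\,\E N\le\liminf_{\varepsilon\downarrow0}\E I_\varepsilon.
\end{equation}
If $a=0$, then $\E I_\varepsilon\to-\mu$, and hence
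\begin{equation}\label{A0}
\E\En+\mu\le q\,\E N.
\end{equation}
If $a$ has density $\omega$, then
$\E I_\varepsilon=-\mu\,\E\{T(0)h_\varepsilon(T(0))\}$, where
$$
h_\varepsilon(y):=\int\frac s{s^2+\varepsilon^2}\,\omega(y-s)\,{\rm d}s.
$$
For $y\le0$ and for $y\ge3$ we have $yh_\varepsilon(y)\ge0$. For $y<0$ the
limit of $yh_\varepsilon(y)$ is at least $|y|/(|y|+3)\ge\min(|y|,1)/4$. For
$0<y<3$, since $\omega$ is $4$-Lipschitz,
$$
|h_\varepsilon(y)|=\Bigl|\int_{-3}^3\frac s{s^2+\varepsilon^2}
\bigl(\omega(y-s)-\omega(y)\bigr){\rm d}s\Bigr|\le24.
$$
Write $p_\pm:=\E\min(T(0)^\pm,1)$. Then \eqref{Fatou} and one more application
of Fatou's lemma yield
\begin{equation}\label{A1}
\E\En+\frac\mu4\,p_-\le q\,\E N+72\mu\,p_+.
\end{equation}

{\it Step 2: comparison of the two signs of $S''/S$.} By \eqref{H1},
$$
\frac{S''(0)}{S(0)}=Y-D,\qquad Y:=\frac\xi{S(0)},\qquad D:=\frac{\mu T(0)}{T(0)-a}.
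$$
Since $S(0)$ is $\F$-measurable, the conditional distribution of $Y$ satisfies
\eqref{H2}. Let $\sigma^2:=\E\{Y^2\mid\F\}$. H\"older's inequality gives
$\E\{|Y|\mid\F\}\ge\sigma/9$. As $Y$ is conditionally centered,
$\E\{Y^-\mid\F\}\ge\sigma/18$, and the Paley--Zygmund inequality gives
$\Pr\{Y^-\ge\sigma/36\mid\F\}\ge36^{-2}$. On the event $\sigma>0$ we also have
$\Theta(|Y|)\le(1+Y^2/\sigma^2)\Theta(\sigma)$, by \eqref{Theta}. Therefore
$$
\E\{\Theta(|Y|)\mid\F\}\le2\Theta(\sigma)\le C\,\E\{\Theta(Y^-)\mid\F\}.
$$
Since $Y^-\le(S''(0)/S(0))^-+|D|$, it follows from \eqref{Theta} and
\eqref{negpart} that
$$
\E\bigl\langle\Theta(|S''/S|)\bigr\rangle\le C\bigl(\E N+\E\En/q+\E\Theta(|D|)\bigr).
$$
Substituting this into \eqref{pospart}, we obtain for every $L>1$
\begin{equation}\label{B}
\E N\cdot\log L\le C\bigl(Lq\,\Pr\{T(0)>a\}+\E N+\E\En/q+\E\Theta(|D|)\bigr).
\end{equation}

{\it Step 3: conclusion.} If $a=0$, then $\Theta(|D|)=\Theta(\mu)\le\mu/q$. By
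\eqref{A0}, the sum of the last two terms in \eqref{B} is at most $\E N$, which
is finite since $N\le2q$. Taking for $L$ a sufficiently large absolute
constant, we get $\E N\le Cq\,\Pr\{T(0)>0\}$. Together with \eqref{A0} this
proves \eqref{abs2}.

Now let $a$ have density $\omega$. If $T(0)\le1$, then
$|D|\le\mu\min(|T(0)|,1)$, and we use $\Theta(|D|)\le|D|/q$. If $T(0)>1$, then
we use
$$
\Theta(|D|)\le\sqrt{|D|}\le q\bigl(1+3/|T(0)-a|\bigr)^{1/2},
$$
and the average of the right side over $a$ is at most $Cq$. Hence
$$
\E\Theta(|D|)\le\frac\mu q(p_-+p_+)+Cq\,\Pr\{T(0)>1\}.
$$
We bound $\E\En$ and $p_-$ by \eqref{A1} and note that
$\Pr\{T(0)>a\}\le\Pr\{T(0)>1\}$. Then \eqref{B} becomes
$$
\E N\cdot\log L\le C\Bigl(Lq\,\Pr\{T(0)>1\}+\E N+\frac\mu q\,p_+\Bigr).
$$
For a sufficiently large absolute constant $L$ this gives
$\E N\le C(q\,\Pr\{T(0)>1\}+\mu p_+/q)$. Substituting this bound into
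\eqref{A1}, we obtain
$$
p_-\le Cp_++C\frac{q^2}\mu\Pr\{T(0)>1\},
$$
which is \eqref{abs1}.
\end{proof}

We can now prove Theorem~\ref{th:tails}. First let $F=g(\etaa)$, where $g$
satisfies \eqref{OU}, and set
\begin{equation}\label{ellipse}
T(\theta):=g(\etaa\cos\theta+\etaa'\sin\theta),\qquad\F:=\sigma(\etaa).
\end{equation}
This is a trigonometric polynomial of degree at most $q$. It is stationary by
the rotation invariance of $(\etaa,\etaa')$. With $g''$ the Hessian matrix,
\eqref{OU} gives
$$
T''(0)=(g''(\etaa)\etaa',\etaa')-(\etaa,\nabla g(\etaa))=-qT(0)+\xi,
$$
where $\xi:=(g''(\etaa)\etaa',\etaa')-\Delta g(\etaa)$. Given $\etaa$, the
variable $\xi$ is a centered Gaussian quadratic form. If $\lambda_j$ are the
eigenvalues of $g''(\etaa)$, then its conditional variance is
$2\sum\lambda_j^2$ and its conditional fourth cumulant is $48\sum\lambda_j^4$.
Hence
\begin{equation}\label{fifteen}
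\E\{\xi^4\mid\F\}\le15\bigl(\E\{\xi^2\mid\F\}\bigr)^2.
\end{equation}
So Lemma~\ref{l:main} applies with $\mu=q$, and \eqref{abs1} is the same as
\eqref{main}.

A general Wiener chaos is an $L^2$-limit of such variables. Passing to the
limit gives \eqref{main} with $\Pr\{F\ge x\}$ in place of $\Pr\{F>x\}$. We apply
this at $x'>x$ and let $x'\downarrow x$ to get \eqref{main} itself.

To prove \eqref{quantile}, let $C\ge1$ be the constant in \eqref{main} and take
$c:=1/(8C)$. If $\Pr\{F\ge x\}\ge p/2$, there is nothing to prove. Otherwise
$\Pr\{F\le-x\}\ge p/2$, and \eqref{main} implies
$$
px/2\le C\,cpx+C(1+q)\,x\,\Pr\{F>cpx\},
$$
which yields \eqref{quantile}. Finally, a non-zero Wiener chaos has an
absolutely continuous distribution, see Shigekawa (1980). Hence $p\to1$ as
$x\downarrow0$, and \eqref{sign} follows from \eqref{quantile}.

\section{Proof of Theorem \ref{th:zero}}\label{sec:2}

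Let $T$ be given by \eqref{ellipse}. By \eqref{abs2} with $\mu=q$, applied to
$g$ and to $-g$, it suffices to show that the zeros of $T$ are almost surely
simple and that
\begin{equation}\label{Rice}
\E N=2\sqrt{2\pi}\,A(g).
\end{equation}

The algebraic set $\{g=0,\nabla g=\boldsymbol0\}$ has dimension at most $d-2$.
Otherwise it would contain a piece of an analytic hypersurface on which $g$ has
zero Cauchy data, and uniqueness in the Cauchy--Kovalevskaya theorem for
\eqref{OU} would give $g\equiv0$. Consider the map
$$
\Phi(\theta,\vv,\vv'):=(\vv\cos\theta-\vv'\sin\theta,\ \vv\sin\theta+\vv'\cos\theta)
$$
from $\T\times\{g=0\}\times\R^d$ to $\R^{2d}$. The zeros $\theta$ of $T$
correspond one-to-one to the preimages $(\theta,\vv,\vv')$ of $(\etaa,\etaa')$,
and at such a zero $T'(\theta)=(\nabla g(\vv),\vv')$.

The points with $\nabla g(\vv)=\boldsymbol0$ form a set of dimension at most
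$2d-1$, so its image has measure zero. At all other points the Jacobian of
$\Phi$ equals $|(\nabla g(\vv),\vv')|/\|\nabla g(\vv)\|$. By Sard's theorem,
almost surely it does not vanish at any preimage of $(\etaa,\etaa')$. Hence the
zeros of $T$ are almost surely simple. Since
$\|\Phi(\theta,\vv,\vv')\|^2=\|\vv\|^2+\|\vv'\|^2$, the area formula gives
$\E N=2\pi\cdot\E|\eta_1|\cdot A(g)$, which is \eqref{Rice}.

\section{Proof of Theorem \ref{th:other}}\label{sec:3}

It suffices to prove \eqref{main} with $M$ in place of $q$. The other claims
then follow as at the end of Section~\ref{sec:1}.

(i) Given $\zetaa$, let $\zetaa'$ be uniform on the unit sphere of the
hyperplane orthogonal to $\zetaa$. Set
$T(\theta):=g(\zetaa\cos\theta+\zetaa'\sin\theta)$ and $\F:=\sigma(\zetaa)$.
Then $T$ is stationary and has degree at most $q$. The derivative $T''(0)$ is
the value at $\zetaa'$ of the spherical Hessian of $g$ at $\zetaa$, and the
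trace of this Hessian is $-q(q+d-2)g(\zetaa)$. So \eqref{H1} holds with
$$
\mu=\frac{q(q+d-2)}{d-1}\le q^2,
$$
and $\xi$ is a quadratic form in $\zetaa'$ with zero trace. Let $\chi^2$ be an
independent chi-square variable with $d-1$ degrees of freedom. Given $\F$, the
product $\chi^2\xi$ is a centered Gaussian quadratic form, so it satisfies
\eqref{fifteen}. Since $\E\chi^8\ge(\E\chi^4)^2$, the variable $\xi$ satisfies
\eqref{fifteen} too. Lemma~\ref{l:main} applies, and
$q^2/\mu=q(d-1)/(q+d-2)\le\min(q,d-1)$.

(ii) We may assume that $g\not\equiv0$. The function $g$ is a linear
combination of the exponentials $e^{i(\kk,\phii)}$ with $\kk\in\Z^d$ and
$\sum k_j^2=\mu$. Let $q$ be the largest value of $\sum|k_j|$ among the
frequencies that occur. Then $\sqrt\mu\le q\le\min(\mu,\sqrt{d\mu})$. Let
$\boldsymbol\varepsilon$ be a vector of independent random signs, independent
of $\phii$. Set $T(\theta):=g(\phii+\theta\boldsymbol\varepsilon)$ and
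$\F:=\sigma(\phii)$. Then $T$ is stationary, has degree at most $q$, and
satisfies \eqref{H1} with
$$
\xi=\sum_{j\ne l}\varepsilon_j\varepsilon_l\,\partial_j\partial_lg(\phii).
$$
By the inequality of Bonami (1970), a polynomial $f$ of degree $k$ in random
signs satisfies $\E f^4\le9^k(\E f^2)^2$. This gives \eqref{H2}. So
\eqref{abs1} holds, and $q^2/\mu\le\min(\mu,d)$.

(iii) By Khintchine's theorem, a symmetric unimodal random variable is
distributed as $VU$, where $U$ is uniform on $[-1,1]$ and $V$ is independent of
$U$. A coordinate of a uniform point of $\Sp_2$ is uniform on $[-1,1]$. Hence
$U$ is distributed as $\sqrt{1-U^2}\cos\varphi$, with $\varphi$ uniform on $\T$
and independent of $U$. We may therefore assume that $X_j=\rho_j\cos\varphi_j$,
where $\phii$ is uniform on $\T^d$ and independent of
$(\rho_1,\ldots,\rho_d)$. Given the radii $\rho_j$, the variable $F$ is a
trigonometric polynomial in $\phii$ all of whose frequencies satisfy
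$\sum|k_j|=\sum k_j^2=q$. The argument for (ii) gives \eqref{abs1} with $\mu=q$,
conditionally on the radii. Taking expectations completes the proof.

\end{document}
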